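\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calp}{\mathcal{P}}
\newcommand{\calh}{\mathcal{H}}
\newcommand{\calt}{\mathcal{T}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\eps}{\epsilon}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\st}[1]{\left\|#1\right\|_{\mathrm{st}}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\poly}{\mathrm{poly}}

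\begin{document}

\title{Testing Stabilizer Rank and Other Clifford-Invariant Properties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The standard measures of how far a quantum state is from being a stabilizer state share one symmetry: they are invariant under the Clifford group. We show that for every fixed $k$, the distance of an unknown pure $n$-qubit state from the states of \emph{stabilizer rank} at most $k$ can be estimated to any additive error with a number of copies independent of $n$. This solves, as far as the dependence on $n$ is concerned, the problem of tolerantly testing stabilizer rank posed by Mehraban and Tahmasbi.

More generally, we characterize the Clifford-invariant properties of pure states that are testable with constantly many copies. Every such property also has a constant-copy distance estimator, and this estimator needs only Pauli and Bell measurements on two copies at a time. The proof adapts the high-rank decompositions and the subcell selection that Bhattacharyya, Fischer and Lovett developed for affine-invariant properties of functions.
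\end{abstract}

\section{Introduction}\label{sec:intro}

In quantum property testing, an algorithm receives copies of an unknown state and has to tell whether the state has a given property or is far from having it; see \cite{MdW} for a survey. The best one can hope for is that the number of copies does not grow with the number of qubits. A prominent example is the theorem of Gross, Nezami and Walter \cite{GNW}, which says that being a stabilizer state can be tested in this way.

For classical objects with a large symmetry group, much more is known than individual examples. The testable properties have been characterized for dense graphs \cite{AFNS} and for affine-invariant properties of functions \cite{Yos}, and in both settings testability implies that distance can be estimated \cite{FN,HL}. Here we prove results of this kind for the Clifford group, and we show that bounded stabilizer rank is testable. We begin with the definitions.

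\subsection{Testability and Clifford Invariance}

Let $\calh_n=(\C^2)^{\otimes n}$. A \emph{state} is a unit vector of $\calh_n$. Inner products are conjugate-linear in the first argument, and $\log$ is to base $2$. For $x=(x',x'')\in V=\F_2^{2n}$, let $W_x=i^{x'\cdot x''}X^{x'}Z^{x''}$ be the corresponding Hermitian Pauli operator. Then $W_xW_y=(-1)^{[x,y]}W_yW_x$, where $[\cdot,\cdot]$ is the standard symplectic form. A unitary is \emph{Clifford} if it conjugates each $W_x$ to some $\pm W_y$. A \emph{stabilizer state} is a state $U\ket{0^n}$ with $U$ Clifford; global phases are allowed.

A \emph{property} $\calp$ consists of a nonempty set of states for each $n$. It is \emph{Clifford-invariant} if these sets are closed under Clifford unitaries. We write $\dist(\psi,\calp)=\inf_{\chi\in\calp}\|\psi-\chi\|$. Since $\calp$ is closed under phases, this distance carries the same information as fidelity or trace distance.

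The property is \emph{testable} if for each $\eps>0$ there is a $t$ such that, for every $n$, some measurement of $\psi^{\otimes t}$ accepts with probability at least $2/3$ when $\psi\in\calp$, and at most $1/3$ when $\dist(\psi,\calp)>\eps$. It is \emph{estimable} if, with the same quantifiers, some measurement returns $\dist(\psi,\calp)\pm\eps$ with probability at least $2/3$. We count only copies, and classical processing is free. A \emph{two-copy algorithm} holds at most two copies at a time, and only measures Pauli operators on one copy or the Bell basis on two.

Our main example is the following. The \emph{stabilizer rank} of a vector is the least number of stabilizer states whose span contains it. The \emph{$\delta$-approximate stabilizer rank} of $\psi$ is the least rank of a vector within distance $\delta$ of $\psi$. These quantities govern the cost of a leading family of classical simulation algorithms \cite{BSS,BBCCGH}. Mehraban and Tahmasbi \cite{MT} list tolerant testing of stabilizer rank as a major open problem. They point out that the available tools apply only to rank one, and that it is already a challenge to separate rank $2$ from rank $2^n/n^2$.

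\begin{question}\label{q:main}
For fixed $k$, can stabilizer rank at most $k$ be tested, and tested tolerantly, with a number of copies independent of $n$?
\end{question}

\subsection{Stabilizer Factors and Templates}

The \emph{Lagrangian} of a stabilizer state $S$ is the $n$-dimensional space $L=\{x:W_xS=\pm S\}$. The function
\[
d(L,L')=n-\dim(L\cap L')
\]
is a metric on Lagrangians. Whenever we speak of the distance $d$ between stabilizer states, we mean the distance between their Lagrangians. The \emph{stabilizer norm} of a vector is $\st{v}=\max_S|\ip{S}{v}|$, the maximum being over stabilizer states. We think of vectors of small stabilizer norm as pseudorandom.

\begin{definition}[Template]
A \emph{shape} is a list of $r\ge0$ nonempty sets $A_1,\dots,A_r\subseteq\F_2^n$. Its \emph{size} is $D=\max(1,\sum_j|A_j|)$. A \emph{template} of this shape is a tuple $\Phi=(\varphi_1,\dots,\varphi_r)\in\bigoplus_j\C^{A_j}$ with Euclidean norm $\|\Phi\|\le2$.
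\end{definition}

\begin{definition}[Stabilizer factor]
A \emph{factor} of shape $(A_1,\dots,A_r)$ is a list of Clifford unitaries $U_1,\dots,U_r$. Its $j$th \emph{cell} consists of the orthonormal stabilizer states $U_j\ket y$, $y\in A_j$, which have a common Lagrangian $L_j$. We put
\[
E_j\varphi_j=\sum_{y\in A_j}\varphi_j(y)\,U_j\ket y,\qquad E\Phi=\sum_jE_j\varphi_j,
\]
and we refer to the factor by its linear map $E$. The \emph{rank} of the factor is $\min_{i\ne j}d(L_i,L_j)$, which is infinite if $r\le1$. A factor of size $D$ is \emph{$\eta$-separated} if its rank is at least $10\log(D/\eta)$.
\end{definition}

\begin{definition}[Fitting a template]
Let $0<\eta\le1/2$. A state $\psi$ \emph{$\eta$-fits} a template $\Phi$ if $\st{\psi-E\Phi}\le\eta$ for some $\eta$-separated factor $E$ of the same shape as $\Phi$.
\end{definition}

An invertible linear relabeling of $A_j$ can be absorbed into $U_j$. The labels of a template of size $D$ can therefore be taken in $\F_2^D$, and its description does not depend on $n$. A template lists the structured pieces of a state without saying where they are.

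\begin{definition}[Regular property]
A Clifford-invariant property $\calp$ is \emph{regular} if for every $\eps>0$ there are $\eta>0$ and $n_0$ such that the following holds for $n\ge n_0$. If $\chi\in\calp$, and $\chi$ and $\psi$ both $\eta$-fit some template, then $\dist(\psi,\calp)\le\eps$.
\end{definition}

\subsection{Main Results}

Our first theorem answers Question~\ref{q:main}.

\begin{theorem}[Stabilizer rank]\label{thm:rank}
For every $k$, the property of having stabilizer rank at most $k$ is estimable by a two-copy algorithm. For fixed $k$, additive error $\eps$ is achieved with $2^{2^{\poly(1/\eps)}}$ copies.
\end{theorem}

The $\delta$-approximate rank of $\psi$ is at most $k$ exactly when some state of rank at most $k$ has fidelity at least $1-\delta^2$ with $\psi$. So for all $\delta\ge0$ and $\eps>0$, constantly many copies distinguish $\delta$-approximate rank at most $k$ from $(\delta+\eps)$-approximate rank at least $k+1$. No gap between the two ranks is needed.

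Our second theorem covers all Clifford-invariant properties.

\begin{theorem}[Characterization]\label{thm:main}
For a Clifford-invariant property $\calp$, the following are equivalent.
\begin{enumerate}
\item $\calp$ is testable.
\item $\calp$ is regular.
\item $\calp$ is estimable by a two-copy algorithm.
\end{enumerate}
\end{theorem}

The characterization also gives lower bounds. Say that a state has \emph{nullity} at most $k$ if it equals $U(\varphi\otimes\ket{0\cdots0})$, where $U$ is Clifford and $\varphi$ is a state on at most $k$ qubits.

\begin{corollary}\label{cor:apps}
\begin{enumerate}
\item[(a)] Let $k(n)\ge 1$ satisfy $k(n)\le2^n/n^3$ for large $n$. Having stabilizer rank at most $k(n)$ is testable if and only if $k(n)$ is bounded.
\item[(b)] Fix a state $\chi_n$ for each $n$. Being Clifford-equivalent to $\chi_n$ is testable if and only if, for every $\eps>0$, there is a $k$ such that each $\chi_n$ is within $\eps$ of a state of nullity at most $k$.
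\end{enumerate}
\end{corollary}

Our bounds are large, and we do not determine the optimal dependence on $k$ and $\eps$.

\subsection{Overview of the Proof}

The results rest on two statements. The first says that a template can be found from constantly many copies.

\begin{theorem}[Learning a template]\label{thm:learn}
For every $\eta\in(0,1/2]$ there is a two-copy algorithm that uses $2^{2^{O(1/\eta^2)}}$ copies of $\psi$ and outputs a template $\Phi$ of size $2^{2^{O(1/\eta^2)}}$. With probability at least $0.9$, the state $\psi$ $\eta$-fits $\Phi$.
\end{theorem}

The second says that a Clifford-invariant test can see nothing else. Let $\calt_t(\psi)$ be the average of $(U|\psi\rangle\langle\psi|U^\dagger)^{\otimes t}$ over a uniformly random Clifford unitary $U$.

\begin{theorem}[Counting]\label{thm:count}
For every $t$ and $\eps>0$ there are $\eta>0$ and $n_0$ such that, if $n\ge n_0$ and $\psi,\chi$ both $\eta$-fit some template, then $\|\calt_t(\psi)-\calt_t(\chi)\|_1\le\eps$.
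\end{theorem}

The difficulty in Theorem~\ref{thm:learn} is that the factor itself cannot be learned: even one Lagrangian takes $\Theta(n^2)$ bits to describe. We get around this with the main idea of Bhattacharyya, Fischer and Lovett \cite{BFL}. They represent each cell of a coarse high-rank factor by a randomly selected cell of a much finer one. The $L^2$ error on every selected subcell is small as a function of the complexity of the \emph{coarse} factor. It need not be small as a function of the complexity of the fine one.

In our setting the fine object is a \emph{filter}, the projector onto a joint eigenspace of boundedly many sampled Pauli operators. For each cell of the coarse factor we select a filter that turns $\psi$, up to a small $L^2$ error, into a stabilizer state with the Lagrangian of that cell. We fix the error after bounding the complexity of the coarse factor, and only then choose the number of sampled operators. The filtered states are accurate enough to serve as references for measuring both the rank of the factor and the entries of the template.

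\subsection{Previous Work}

Bell difference sampling, the stabilizer test and the description of the Clifford commutant are due to Gross, Nezami and Walter \cite{GNW}. Tolerant stabilizer testers were given by Grewal, Iyer, Kretschmer and Liang \cite{GIKL24}, and with a polynomial gap between the two fidelities in \cite{AD,ABD,BvDH,MT}. Chen, Gong, Ye and Zhang \cite{CGYZ} estimate stabilizer fidelity to additive error, with a number of copies that grows with $n$.

For rank $k\ge2$, constantly many copies distinguish a state of rank at most $k$ from a Haar-random state \cite{MT}; see \cite{SL} for improved bounds. These tests detect stabilizer fidelity, so they do not separate rank $k$ from rank $k+1$. Shadow tomography \cite{Aar} estimates the distance from rank $k$ with $\poly(n,k,1/\eps)$ copies. Dutt \cite{Dutt} learns states of rank $k$ in time $\poly(n,2^k,1/\eps)$. Arunachalam and Dutt \cite{AD2} compute a decomposition of an arbitrary state into a low-rank part and a part of small stabilizer fidelity, at a cost that depends on $n$. To our knowledge, no tester with copy complexity independent of $n$ was known for any $k\ge2$, even without tolerance.

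Bittel and Leone \cite{BL} used the commutant to show that the Clifford orbit of a state of high stabilizer entropy looks Haar-random. This is essentially Theorem~\ref{thm:count} for the empty template.

On the classical side, the use of a coarse and a fine partition goes back to Alon, Fischer, Krivelevich and Szegedy \cite{AFKS}, and \cite{BFL} combined it with algebraic rank. Our characterization is modeled on \cite{AFNS,Yos}. The passage from testing to estimation follows the plan of Fischer and Newman \cite{FN} and of Hatami and Lovett \cite{HL}.

\subsection{Further research}

Three questions remain open.
\begin{enumerate}
\item Do $\poly(k,1/\eps)$ copies suffice to test stabilizer rank at most $k$?
\item Which Clifford-invariant properties are testable with one-sided error?
\item Does Theorem~\ref{thm:main} have an analog for mixed states?
\end{enumerate}

\section{Map of the proof}

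Section~\ref{sec:tools} collects known facts and shows how to obtain high rank. Section~\ref{sec:decomp} proves Theorem~\ref{thm:learn}. Section~\ref{sec:count} proves Theorem~\ref{thm:count} and then the main results. We describe the components here, with the origins of those that are borrowed.

\subsection{Rank and Cleanup}

Distant stabilizer states are nearly orthogonal. The stabilizer states that correlate with $\psi$ therefore lie in boundedly many clusters. By merging clusters we make their mutual distances large compared with their radius (Lemma~\ref{lem:rank}). We then expand $\psi$ in one stabilizer basis per cluster, and choose a threshold below which there is a band of coefficients with little energy. The large coefficients form the template, the band is an $L^2$ error, and the small coefficients are negligible against nearby stabilizer states (Lemma~\ref{lem:cleanup}). This corresponds to the three-part decomposition of \cite{BFL}.

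\subsection{Filter Selection}

We first show that a random filter isolates any approximate local maximizer of the overlap with $\psi$ (Lemma~\ref{lem:filter}). The comparison with neighboring stabilizer states comes from \cite{GIKL24}. The use of approximate local maximizers and of post-selection on sampled Pauli operators comes from \cite{CGYZ}. Those works go on to learn the stabilizer state. We stop after boundedly many samples and use the filtered state in its place.

\subsection{Counting and Transport}

The averaged state $\calt_t(\psi)$ is controlled by finitely many multilinear expressions in $\psi$. One inequality (Lemma~\ref{lem:vn}) shows that these expressions ignore both the pseudorandom part and the cross terms between cells.

Finally, if two states fit the same template, then any short list of stabilizer states can be carried from one to the other while nearly preserving all inner products (Lemma~\ref{lem:transport}). This turns a template into an estimate of distance. Theorem~\ref{thm:rank} needs only learning and transport; it uses neither the commutant nor the inverse theorem.

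\section{Tools of the Proof}\label{sec:tools}

\subsection{States and Norms}

For a state $u$ we put
\[
\hat u(x)=\ip{u}{W_xu},\qquad p_u(x)=2^{-n}\hat u(x)^2,\qquad q_u(x)=\sum_{y\in V}p_u(y)p_u(x+y).
\]
Both $p_u$ and $q_u$ are probability distributions on $V$. We use the following standard facts of the stabilizer formalism.

\begin{fact}\label{fact:stab}
Let $S=U\ket{0^n}$ and $S'$ be stabilizer states, and let $L$ be the Lagrangian of $S$.
\begin{enumerate}
\item[(a)] $L$ is its own symplectic complement, and $\hat S(x)^2=1_L(x)$. The states $W_sS$, with one $s$ from each coset of $L$, form an orthonormal basis. Up to phases it is the basis $\{U\ket y\}$, and we call it the \emph{$L$-basis}.
\item[(b)] $|\ip{S}{S'}|$ is either $0$ or $2^{-d(S,S')/2}$. Hence the coefficients of $S'$ in the $L$-basis have $\ell_1$ norm $2^{d(S,S')/2}$.
\item[(c)] Up to phase there are $2^{O(n^2)}$ stabilizer states. Up to phase, the amplitudes of each lie in $2^{-j/2}\{0,\pm1,\pm i\}$ for some integer $j$.
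\item[(d)] Projecting one qubit of a stabilizer state onto $\ket0$ gives a multiple of a stabilizer state. Hence $\st{v\otimes\ket0}=\st v$.
\end{enumerate}
\end{fact}

For states $u,v$ let $\beta(u,v)=\sum_xq_u(x)\hat v(x)^2$, and let $\beta(u)=\beta(u,u)$.

\begin{theorem}[Bell difference sampling \cite{GNW,GIKL23,GIKL24}]\label{thm:bell}
The sum of the outcomes of two Bell measurements, each made on $u\otimes u$, has distribution $q_u$. Moreover,
\[
\beta(u)=2^{-n}\sum_x\hat u(x)^6\qquad\text{and}\qquad\frac{4\beta(u)-1}{3}\le\st u^2\le\beta(u)^{1/6}.
\]
\end{theorem}

If we draw $x$ from $q_u$, measure $W_x$ on two copies of $v$ and multiply the outcomes, we get a random sign with mean $\beta(u,v)$. Thus a two-copy algorithm can estimate $\beta(u,v)$.

\begin{theorem}[Inverse theorem \cite{BvDH}; see also \cite{AD,ABD,MT}]\label{thm:inv}
There is an absolute constant $c>0$ such that $\st u^2\ge c\,\beta(u)^{112}$ for every state $u$.
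\end{theorem}

We also need two estimates for random choices.

\begin{lemma}\label{lem:random}
\begin{enumerate}
\item[(a)] For stabilizer states $S,S'$ and a uniformly random Clifford unitary $G$, we have $\Pr[d(GS,S')<\rho]\le2^{\rho+1-n}$.
\item[(b)] Fix $m$ and $\zeta>0$. A uniformly random unit vector in a subspace of $\calh_n$ of codimension at most $m$ has stabilizer norm at most $\zeta$ with probability $1-o(1)$ as $n\to\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
Conjugation by $G$ sends a nonzero element of $V$ to a uniformly random nonzero element. So the Lagrangians of $GS$ and $S'$ share at most $2$ elements in expectation, and Markov's inequality gives (a). In (b), the overlap with a fixed stabilizer state exceeds $\zeta$ with probability at most $(1-\zeta^2)^{2^n-m-1}$. Take a union bound using Fact~\ref{fact:stab}(c).
\end{proof}

\subsection{Stabilizer Factors and their Rank}\label{subsec:rank}

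High rank makes the map $E$ almost an isometry.

\begin{lemma}\label{lem:iso}
If $E$ is $\eta$-separated, then $\|E^\dagger E-I\|\le\eta$. Consequently, for a state $v$ and $g=v-EE^\dagger v$, we have $\|E^\dagger g\|=O(\eta)$ and $\|g\|^2=1-\|E^\dagger v\|^2+O(\eta)$.
\end{lemma}
\begin{proof}
The matrix $E^\dagger E-I$ has at most $D$ rows, and by Fact~\ref{fact:stab}(b) its entries have modulus at most $(\eta/D)^5$. The other two claims follow from $E^\dagger g=(I-E^\dagger E)E^\dagger v$ and from expanding $\|g\|^2$.
\end{proof}

For the rest of this section and all of Section~\ref{sec:decomp}, fix $\tau\in(0,1/6]$ and set
\begin{gather*}
N=\lceil32/\tau^2\rceil,\qquad \Delta_0=\lceil4\log(4/\tau)\rceil+2,\qquad \Delta_1=\lceil\log_{6/5}\tau^{-2}\rceil,\qquad \ell_*=\lceil8N/\tau^2\rceil,\\
\theta(\Delta)=2^{-\Delta}(\tau^2/12)^{\ell_*},\qquad D(\Delta)=8N\theta(\Delta)^{-2},\qquad \rho(\Delta)=\lceil10\log(D(\Delta)/\tau)\rceil.
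\end{gather*}
Let $\Delta_*$ be the result of applying $\Delta\mapsto\Delta+\rho(\Delta)$ a total of $N$ times, starting from $2\Delta_0+\Delta_1$. Let $\theta_*,D_*,\rho_*$ be the values of the three functions at $\Delta_*$. Since $\rho(\Delta)=20\Delta+\poly(1/\tau)$, we have
\[
\Delta_*,\ \rho_*=2^{O(1/\tau^2)}\qquad\text{and}\qquad D_*,\ 1/\theta_*=2^{2^{O(1/\tau^2)}}.
\]

Call a stabilizer state $S$ \emph{$\sigma$-heavy} for $\psi$ if $|\ip S\psi|\ge\sigma$. Call a family of stabilizer states \emph{spread} if its pairwise distances are at least $\Delta_0$.

\begin{lemma}\label{lem:pack}
For $\sigma\ge\tau/4$, a spread family of states that are $\sigma$-heavy for $\psi$ has at most $2/\sigma^2$ members.
\end{lemma}
\begin{proof}
Let the members be $S_1,\dots,S_m$, with phases chosen so that $\ip{S_i}\psi\ge\sigma$. Then
\[
m^2\sigma^2\le\Big\|\sum_iS_i\Big\|^2\le m+m^22^{-\Delta_0/2}\le m+m^2\sigma^2/2.\qedhere
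\]
\end{proof}

\begin{lemma}[Obtaining high rank]\label{lem:rank}
Let $\mathcal S$ be a finite list of stabilizer states whose spread sublists have at most $N$ members. Knowing only the numbers $\min(d(S,S'),\rho_*)$ for $S,S'\in\mathcal S$, one can choose $S_1,\dots,S_r\in\mathcal S$ with $r\le N$, and a number $\Delta\le\Delta_*$, such that:
\begin{itemize}
\item $d(S_i,S_j)\ge\rho(\Delta)$ for $i\ne j$;
\item every stabilizer state within distance $\Delta_0+\Delta_1$ of $\mathcal S$ is within distance $\Delta$ of some $S_j$.
\end{itemize}
\end{lemma}
\begin{proof}
Start with a maximal spread sublist and $\Delta=2\Delta_0+\Delta_1$. The second condition holds. As long as two chosen states are at distance less than $\rho(\Delta)$, drop one of them and replace $\Delta$ by $\Delta+\rho(\Delta)$. This preserves the second condition and happens at most $N$ times. All comparisons of distances use thresholds that are at most $\rho_*$.
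\end{proof}

\section{Decomposition Theorems}\label{sec:decomp}

We first build a decomposition from approximate knowledge of a state in a few stabilizer bases. We then show how to obtain that knowledge from copies of the state.

\subsection{Cleanup and Decomposition}

We state the next lemma for two states, because Section~\ref{subsec:transport} needs a common factor for a pair. The two states may coincide.

\begin{lemma}[Cleanup]\label{lem:cleanup}
Let $\psi^1,\psi^2$ be states, let $\Delta\ge0$, and let $U_1,\dots,U_r$ be Clifford unitaries with $r\le N$. Suppose that the Lagrangians $L_j$ of the states $U_j\ket{0^n}$ have pairwise distances at least $\rho(\Delta)$. Suppose also that every state that is $\tau$-heavy for $\psi^1$ or $\psi^2$ is within distance $\Delta$ of some $L_j$. Let $a_j^\nu:\F_2^n\to\C$ satisfy
\[
\|a_j^\nu\|\le2\qquad\text{and}\qquad\big|a_j^\nu(y)-\ip{U_j\ket y}{\psi^\nu}\big|\le\theta(\Delta)\quad\text{for all }y.
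\]
Then from $\Delta$ and the functions $a_j^\nu$ alone one can compute sets $A_j\subseteq\mathrm{supp}(a_j^1)\cup\mathrm{supp}(a_j^2)$ with the following properties. After discarding the indices with $A_j$ empty, the factor $E$ given by the $U_j$ and $A_j$ has size at most $D(\Delta)$ and is $\tau$-separated. Moreover, $\Phi^\nu=(a_j^\nu|_{A_j})_j$ satisfies $\st{\psi^\nu-E\Phi^\nu}\le3\tau$ for $\nu=1,2$.
\end{lemma}
\begin{proof}
If $r=0$, then no stabilizer state is $\tau$-heavy and we are done. Otherwise put $\theta_\ell=2^{-\Delta}(\tau^2/12)^\ell$. The squared moduli of all entries of all the $a_j^\nu$ sum to at most $8N$. So for some $0\le\ell<\ell_*$, the entries with modulus in $[\theta_{\ell+1},\theta_\ell)$ contribute at most $\tau^2$ to this sum. Let
\[
A_j=\{y:\ |a_j^\nu(y)|\ge\theta_\ell\text{ for some }\nu\}.
\]
Then $|A_j|\le8\theta_\ell^{-2}$, which gives the bounds on size and rank.

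Fix $\nu$ and drop it from the notation. By the Cauchy--Schwarz inequality, $\varphi_j=a_j|_{A_j}$ has $\|\varphi_j\|_1\le6/\theta_\ell$. Let $S$ be a stabilizer state, let $L_j$ be nearest to $S$ among $L_1,\dots,L_r$, and let $d=d(S,L_j)$. Every other $L_i$ is at distance at least $\rho(\Delta)/2$ from $S$. Hence
\[
\sum_{i\ne j}|\ip S{E_i\varphi_i}|\le2D(\Delta)\,2^{-\rho(\Delta)/4}\le\tau.
\]
It remains to show that $|\ip S{\psi-E_j\varphi_j}|\le2\tau$.

Suppose that $2^{d/2}>6/(\tau\theta_\ell)$. Then $d>\Delta$, so $|\ip S\psi|<\tau$. Also $|\ip S{E_j\varphi_j}|\le2^{-d/2}\|\varphi_j\|_1\le\tau$.

Suppose instead that $2^{d/2}\le6/(\tau\theta_\ell)$. The coefficient vector of $\psi-E_j\varphi_j$ in the basis $\{U_j\ket y\}$ is a sum of two vectors. One consists of the entries of $a_j$ outside $A_j$ with modulus at least $\theta_{\ell+1}$, and has Euclidean norm at most $\tau$. The other has entries of modulus at most $\theta_{\ell+1}+\theta(\Delta)\le2\theta_{\ell+1}$. By Fact~\ref{fact:stab}(b),
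\[
|\ip S{\psi-E_j\varphi_j}|\le\tau+2^{d/2}\cdot2\theta_{\ell+1}\le2\tau.\qedhere
\]
\end{proof}

\begin{theorem}[Decomposition Theorem]\label{thm:decomp}
For any two states $\psi,\chi$ there is a $\tau$-separated factor $E$ of size at most $D_*$ such that $\st{v-EE^\dagger v}\le3\tau$ for $v=\psi$ and for $v=\chi$.
\end{theorem}
\begin{proof}
List, up to phase, all stabilizer states that are $\tau$-heavy for $\psi$ or for $\chi$. By Lemma~\ref{lem:pack}, a spread sublist has at most $4/\tau^2\le N$ members. Apply Lemma~\ref{lem:rank}, and then Lemma~\ref{lem:cleanup} with the exact coefficients.
\end{proof}

\subsection{Filter Selection}

Fix the input state $\psi$, and write $p=p_\psi$ and $q=q_\psi$. Let $S$ be a stabilizer state with Lagrangian $L$. For $s\in V/L$ put $w(s)=|\ip{W_sS}\psi|^2$. Then
\begin{equation}\label{eq:parseval}
\sum_{x\in L}(-1)^{[x,s]}p(x)\;=\;\sum_{z\in V/L}w(z)w(z+s)\;=\;p(s+L).
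\end{equation}
To see this, apply a Clifford unitary so that $S=\ket{0^n}$. Then $|\hat\psi(x',x'')|=|\sum_y\overline{\psi(y+x')}\psi(y)(-1)^{x''\cdot y}|$, and both equalities are Parseval's identity in the variable $x''$.

\begin{definition}[Filters and peaks]
A \emph{filter} is a projector $\Pi=\prod_i(I\pm W_{x_i})/2$, where the $W_{x_i}$ commute. It \emph{$\delta$-isolates} a stabilizer state $S$ if $\|\Pi\psi\|\ge\tau/2$ and the \emph{filtered state} $u=\Pi\psi/\|\Pi\psi\|$ satisfies $\|u-S\|\le\delta$.

A stabilizer state $S$ is a \emph{peak} if it is $\tau$-heavy and $|\ip{S'}\psi|^2\le\frac65|\ip S\psi|^2$ for every stabilizer state $S'$ with $d(S,S')\le1$.
\end{definition}

We can prepare the filtered state by measuring the $W_{x_i}$ on a copy of $\psi$ and post-selecting. For $\delta\le\tau/4$, an isolated state is $(\tau/4)$-heavy, because $\ip u\psi=\|\Pi\psi\|$. By Fact~\ref{fact:stab}(b), the filter determines it up to phase.

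\begin{lemma}\label{lem:filter}
Let $S$ be a peak with Lagrangian $L$, and let $x_1,\dots,x_M$ be independent samples from $q$. Let $\Pi$ be the filter formed from those $x_i$ that lie in $L$, with signs chosen so that $\Pi S=S$. Then
\[
\E\,\big\|\Pi\psi-\ip S\psi S\big\|^2\le(1-\tau^8/8)^M.
\]
\end{lemma}
\begin{proof}
Fix $s\notin L$. The four vectors $(S+i^jW_sS)/\sqrt2$ are stabilizer states at distance $1$ from $S$. For one of them, the two terms of the inner product with $\psi$ make an angle of at most $\pi/4$. Its squared overlap with $\psi$ is then at least
\[
\tfrac12\Big(w(0)+w(s)+\sqrt{2w(0)w(s)}\Big).
\]
If $w(s)\ge w(0)/2$, this is at least $\frac54w(0)$, which is impossible for a peak. Hence $w(s)<w(0)/2$.

Let $L^0=\{x\in L:[x,s]=0\}$ and $L^1=L\setminus L^0$. By \eqref{eq:parseval},
\begin{align*}
p(L^0)&=\tfrac14\sum_z\big(w(z)+w(z+s)\big)^2\ge\tfrac12w(0)^2,\\
p(L^1)&=\tfrac14\sum_z\big(w(z)-w(z+s)\big)^2\ge\tfrac18w(0)^2,
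\end{align*}
where the inequalities keep only the terms $z=0$ and $z=s$. Therefore $q(L^1)\ge2p(L^0)p(L^1)\ge\tau^8/8$.

The filter annihilates $W_sS$ if some sample lies in $L^1$, and fixes it otherwise. So each vector of the $L$-basis other than $S$ survives with probability at most $(1-\tau^8/8)^M$. Summing with the weights $w(s)$ proves the lemma.
\end{proof}

In the next theorem the error $\delta$ is arbitrary, while the covering radius depends only on $\tau$.

\begin{theorem}[Filter Selection]\label{thm:select}
For $0<\delta\le\tau/4$, there is a two-copy algorithm that uses $(1/\delta)^{O(\tau^{-8})}$ copies and outputs a list of at most that many filters. With probability at least $0.95$:
\begin{itemize}
\item every filter in the list $\delta$-isolates some stabilizer state;
\item every $\tau$-heavy state is within distance $\Delta_0+\Delta_1$ of one of the isolated states.
\end{itemize}
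\end{theorem}
\begin{proof}
From a $\tau$-heavy state that is not a peak, we can move a distance of at most $1$ and multiply the squared overlap by more than $6/5$. So every $\tau$-heavy state is within distance $\Delta_1$ of a peak. Fix a maximal spread family $\mathcal K$ of peaks. It has at most $N$ members by Lemma~\ref{lem:pack}, and it suffices to isolate each of them, up to phase.

Draw $M=O(\tau^{-8}\log(1/\delta))$ samples from $q$. The \emph{candidates} are the at most $3^M$ filters formed from a commuting subset of the samples and a choice of signs. By Lemma~\ref{lem:filter}, Markov's inequality and a union bound over $\mathcal K$, with probability at least $0.99$ every $S\in\mathcal K$ has a candidate $\Pi$ with $\Pi S=S$ and
\[
\|\Pi\psi-\ip S\psi S\|^2\le\tau^2\delta^2/100.
\]
For such a candidate, $\|\Pi\psi\|\ge\tau$ and $|\ip Su|^2\ge1-\delta^2/100$. Theorem~\ref{thm:bell} then gives $\beta(u)\ge1-0.06\delta^2$.

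For each candidate, estimate $\|\Pi\psi\|^2$ to within $\tau^2/4$, and discard the candidate if the estimate is below $\tau^2/2$. For each remaining candidate, estimate $\beta(u)$ to within $0.1\delta^2$, and discard it if the estimate is below $1-0.2\delta^2$. Each attempt to prepare $u$ succeeds with probability at least $\tau^2/4$. So with $\poly(M,1/\delta)$ copies per candidate, all estimates are accurate with probability at least $0.99$.

In that event the candidates described above are kept. Conversely, every kept candidate has $\|\Pi\psi\|\ge\tau/2$ and $\beta(u)\ge1-0.3\delta^2$. By Theorem~\ref{thm:bell}, $\st u^2\ge1-0.4\delta^2$. Hence some stabilizer state $S$ satisfies $\|u-S\|^2=2-2\st u\le\delta^2$.
\end{proof}

\subsection{Learning a Template}

We need coordinates on a cell that can be specified without knowing its Lagrangian.

\begin{observation}\label{obs:frame}
Let $S$ be a stabilizer state with Lagrangian $L$, and let $b_1,\dots,b_m\in V$ be linearly independent modulo $L$. For $y\in\F_2^m$ put $P_y=W_{b_1}^{y_1}\cdots W_{b_m}^{y_m}$. Then some Clifford unitary $U$ satisfies $U\ket{y,0^{n-m}}=P_yS$ for all $y$.
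\end{observation}
\begin{proof}
We may assume that $S=\ket{0^n}$. The $X$-parts of the $b_l$ are then linearly independent. After conjugating by a circuit of CNOT gates, the $l$th operator has the form $i^{\alpha_l}X_lZ^{z_l}$. Thus
\[
P_y\ket{0^n}=i^{\sum_l\alpha_ly_l}(-1)^{\sum_{l<l'}z_l(l')y_ly_{l'}}\ket{y,0^{n-m}}.
\]
These phases are produced by phase gates and controlled-$Z$ gates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:learn}]
Take $\tau=\eta/3$, and set
\[
K=\big\lceil(4/\tau)^6\theta_*^{-2}\ln(100N\theta_*^{-2})\big\rceil,\qquad K'=K+\lceil\log(100N)\rceil,\qquad \delta=\frac{\min(2^{-\rho_*},\tau\theta_*)}{1000NK'}.
\]
These numbers depend only on the bounds of Section~\ref{subsec:rank}. Run the algorithm of Theorem~\ref{thm:select} with this $\delta$, and assume that it succeeds. We take enough samples for all the numerical estimates below to be accurate simultaneously with probability at least $0.99$.

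\emph{Choosing the Lagrangians.} Let $u,u'$ be two filtered states, and let $S,S'$ be the states that the filters isolate. By Fact~\ref{fact:stab}(a), $\beta(S,S')=2^{-d(S,S')}$. The experiment with mean $\beta(u,u')$ uses six registers, so $|\beta(u,u')-\beta(S,S')|\le12\delta$. An estimate of $\beta(u,u')$ to within $\delta$ therefore determines $\min(d(S,S'),\rho_*)$.

The isolated states are $(\tau/4)$-heavy, so Lemma~\ref{lem:pack} allows us to apply Lemma~\ref{lem:rank}. We obtain a number $\Delta\le\Delta_*$ and filters $\Pi_1,\dots,\Pi_r$, with filtered states $u_j$, isolated states $S_j$ and Lagrangians $L_j$. These Lagrangians satisfy the hypotheses of Lemma~\ref{lem:cleanup}.

\emph{Finding the heavy basis vectors.} Draw fresh samples $x_1,\dots,x_K$ from $q$. Fix $j$, and define $w$ with respect to $S_j$. At most $\theta_*^{-2}$ cosets $s$ have $w(s)\ge\theta_*^2$. For each of them, \eqref{eq:parseval} gives
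\[
q(s+L_j)\ge p(L_j)\,p(s+L_j)\ge w(0)^3w(s)\ge(\tau/4)^6\theta_*^2.
\]
So with probability at least $0.99$, for every $j$, each $\theta_*$-heavy vector of the $L_j$-basis equals some $W_{x_i}S_j$ up to phase.

\emph{Finding their labels.} Let $Y$ be the span of $x_1,\dots,x_K$. For each $j$, draw $z_1,\dots,z_{K'}$ from $q_{u_j}$. This distribution is within total variation distance $4\delta$ of the uniform distribution on $L_j$. At a total cost of $0.01$ in probability, we may thus treat all these samples as uniform. An element $x\notin L_j$ then has $[x,z_l]=0$ for all $l$ with probability $2^{-K'}$. Hence, with probability at least $0.99$,
\[
Y\cap L_j=\{x\in Y:[x,z_l]=0\text{ for all }l\}
\]
holds for every $j$, and these spaces are known to us. Choose a basis of $Y$ modulo $Y\cap L_j$. Let $U_j$ and the operators $P_y$ be given by Observation~\ref{obs:frame} for this basis and $S_j$. We do not know $U_j$. But for each $i$ we can compute the label $y$ for which $W_{x_i}S_j$ is proportional to $P_yS_j=U_j\ket{y,0}$.

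\emph{Estimating the coefficients.} For each such label $y$, the coefficient $\ip{P_yS_j}\psi$ is within $\delta$ of
\[
\ip{P_yu_j}\psi=\frac{\ip\psi{\Pi_jP_y^\dagger\psi}}{\|\Pi_j\psi\|}.
\]
The operator $\Pi_jP_y^\dagger$ is an average of known Pauli operators with known phases, and the denominator is at least $\tau/2$. So $\poly(1/\delta)$ single-copy Pauli measurements estimate this ratio to within $\delta$. Let $a_j(y,0)$ be the estimate, and let $a_j$ be zero on all other labels.

The estimated entries have error at most $2\delta\le\theta_*$, and all other true coefficients have modulus less than $\theta_*\le\theta(\Delta)$. The Euclidean norm of the errors on all estimated entries is at most $2\delta\sqrt{NK}\le\tau$. In particular, $\|a_j\|\le2$. Apply Lemma~\ref{lem:cleanup} with $\psi^1=\psi^2=\psi$, and output the resulting $\Phi$. The factor $E$ is $\tau$-separated and has size at most $D_*$, and $\st{\psi-E\Phi}\le3\tau=\eta$. By Lemma~\ref{lem:iso}, $\|\Phi\|\le\|E^\dagger\psi\|+\tau\le2$. Thus $\Phi$ is a template and $\psi$ $\eta$-fits it.

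The failure probabilities add up to less than $0.1$. The number of copies is $(1/\delta)^{O(\tau^{-8})}=2^{2^{O(1/\eta^2)}}$. If the algorithm exceeds this budget or meets inconsistent data, it outputs the empty template.
\end{proof}

\section{Counting and Testability}\label{sec:count}

\subsection{Counting Invariants inside Cells}

Let $\Sigma_t$ be the set of $t$-dimensional subspaces $\Gamma\subseteq\F_2^t\times\F_2^t$ that contain the all-ones vector and satisfy $|y|\equiv|z|\pmod4$ for all $(y,z)\in\Gamma$. Here $|\cdot|$ denotes Hamming weight. Put
\[
r(\Gamma)=\sum_{(y,z)\in\Gamma}|y\rangle\langle z|,\qquad R(\Gamma)=r(\Gamma)^{\otimes n}.
\]
We regard $R(\Gamma)$ as an operator on $\calh_n^{\otimes t}$, whose $i$th tensor factor acts on the $i$th qubits of the $t$ registers.

\begin{theorem}[{\cite[Theorem 4.3]{GNW}}]\label{thm:comm}
For $n\ge t-1$, the operators $R(\Gamma)$, $\Gamma\in\Sigma_t$, form a basis of the space of operators that commute with $U^{\otimes t}$ for every Clifford unitary $U$.
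\end{theorem}

Let $\calo_t$ be the group of invertible $t\times t$ matrices over $\F_2$ that preserve weight modulo $4$. The identity $|y+y'|=|y|+|y'|-2|y\wedge y'|$ shows that $B^{\mathsf T}=B^{-1}$ for $B\in\calo_t$. In particular, all rows and columns of $B$ have odd weight, and the graph $\{(Bz,z)\}$ lies in $\Sigma_t$. The corresponding operator $R(B)$ is the unitary that applies $B$ to the $t$-tuple of computational basis labels. We put
\[
I_B(v)=\ip{v^{\otimes t}}{R(B)v^{\otimes t}}.
\]
For large $n$, only these invariants matter.

\begin{lemma}\label{lem:twirl}
For $n\ge n_0(t)$ and all states $\psi,\chi$,
\[
\|\calt_t(\psi)-\calt_t(\chi)\|_1=O_t\Big(2^{-n/2}+\max_{B\in\calo_t}|I_B(\psi)-I_B(\chi)|\Big).
\]
\end{lemma}
\begin{proof}
By the same weight identity, each $\Gamma\in\Sigma_t$ is self-dual under the dot product. Let $N_\Gamma=\{z:(0,z)\in\Gamma\}$, and let $e=e(\Gamma)$ be its dimension. By self-duality, the second projection of $\Gamma$ is $N_\Gamma^\perp$. So $\{y:(y,0)\in\Gamma\}$ also has dimension $e$. Apart from zero rows and columns, $r(\Gamma)$ is therefore a direct sum of $2^{t-2e}$ all-ones matrices of size $2^e\times2^e$. Its singular values give
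\[
\|R(\Gamma)\|=2^{ne},\qquad\|R(\Gamma)\|_1=2^{n(t-e)}.
\]

If $e=0$, then $\Gamma$ is the graph of a member of $\calo_t$. If $e>0$, take a nonzero $z\in N_\Gamma$. Its weight is divisible by $4$, and $r(\Gamma)X^z=r(\Gamma)Z^z=r(\Gamma)$. Let $W_x^z$ apply $W_x$ to each register in the support of $z$. Then $x\mapsto W_x^z$ is a unitary representation of $V$, and $R(\Gamma)W_x^z=R(\Gamma)$. Hence $Q=\E_xW_x^z$ is an orthogonal projector with $R(\Gamma)Q=R(\Gamma)$. Since $\|Q\psi^{\otimes t}\|^2=4^{-n}\sum_x\hat\psi(x)^{|z|}\le2^{-n}$, we get
\begin{equation}\label{eq:defect}
|\ip{\psi^{\otimes t}}{R(\Gamma)\psi^{\otimes t}}|\le2^{-n/2}\|R(\Gamma)\|\qquad\text{whenever }e(\Gamma)>0.
\end{equation}

Let $H=\calt_t(\psi)-\calt_t(\chi)$. By Theorem~\ref{thm:comm} we can write $H=\sum_\Gamma\alpha_\Gamma R(\Gamma)/\|R(\Gamma)\|_1$, and then $\|H\|_1\le\sum_\Gamma|\alpha_\Gamma|$. Put $\gamma_\Gamma=\tr(R(\Gamma)^\dagger H)/\|R(\Gamma)\|$. If $\Gamma$ is the graph of $B$, then $|\gamma_\Gamma|=|I_B(\psi)-I_B(\chi)|$. Otherwise $|\gamma_\Gamma|\le2\cdot2^{-n/2}$ by \eqref{eq:defect}.

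Since $\tr(R(\Gamma)^\dagger R(\Gamma'))=2^{n\dim(\Gamma\cap\Gamma')}$, we have $\gamma=J\alpha$, where
\[
J_{\Gamma,\Gamma'}=2^{-n\left(t-\dim(\Gamma\cap\Gamma')+e(\Gamma)-e(\Gamma')\right)}.
\]
Intersecting $0\times N_{\Gamma'}$ with $\Gamma\cap\Gamma'$ shows that $e(\Gamma)\ge e(\Gamma')-(t-\dim(\Gamma\cap\Gamma'))$. So all entries of $J$ are at most $1$. The diagonal entries equal $1$, and an off-diagonal entry is at most $2^{-n}$ unless $e(\Gamma')>e(\Gamma)$. When $\Sigma_t$ is ordered by $e$, the matrix $J$ is thus within $O_t(2^{-n})$ of a unitriangular matrix with entries in $[0,1]$. Hence $\|J^{-1}\|=O_t(1)$ for large $n$, and the lemma follows.
\end{proof}

Call $B\in\calo_s$ \emph{connected} if $s\ge2$ and the bipartite graph that joins row $b$ to column $a$ whenever $B_{ba}=1$ is connected. Every row of a connected matrix has weight at least $3$. Indeed, if the only $1$ of a row were in column $a$, then orthogonality would force all other rows to vanish in column $a$. Define
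\[
\Lambda_B(u_1,\dots,u_s;v_1,\dots,v_s)=\ip{u_1\otimes\dots\otimes u_s}{R(B)(v_1\otimes\dots\otimes v_s)}.
\]
The next lemma plays the part of the Gowers norm bound in \cite{BFL}. It rests on the multiplication of characteristic functions under $R(B)$, which also underlies the quantum convolution of Bu, Gu and Jaffe \cite{BGJ}.

\begin{lemma}\label{lem:vn}
Let $B$ be connected, and let all $2s$ arguments of $\Lambda_B$ have norm at most $1$.
\begin{enumerate}
\item[(a)] $|\Lambda_B|=O(\st v^{1/672})$ for each argument $v$.
\item[(b)] If $B_{ba}=1$ and $u_b,v_a$ are stabilizer states, then $|\Lambda_B|\le2^{-d(u_b,v_a)/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By scaling, it suffices to consider unit vectors. Let $\sigma$ be the reduced state of $R(B)(v_1\otimes\dots\otimes v_s)$ on register $b$. Let $W_x^{(b)}$ denote $W_x$ acting on that register. Because $B^{-1}=B^{\mathsf T}$, we have $R(B)^\dagger W_x^{(b)}R(B)=\pm\prod_{a:B_{ba}=1}W_x^{(a)}$. Therefore
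\[
|\Lambda_B|^2\le\ip{u_b}{\sigma u_b}=2^{-n}\sum_x\hat u_b(x)\,\tr(W_x\sigma)\le2^{-n}\sum_x|\hat u_b(x)|\prod_{a:B_{ba}=1}|\hat v_a(x)|.
\]
All factors are at most $1$. Keeping only $\hat u_b$ and $\hat v_a$ gives (b), by Fact~\ref{fact:stab}(a).

For (a) with $v=v_a$, choose a row $b$ with $B_{ba}=1$. Keep $\hat u_b$, $\hat v_a$ and two more factors. H\"older's inequality with exponents $2,6,6,6$ gives $|\Lambda_B|^2\le\beta(v_a)^{1/6}$, and Theorem~\ref{thm:inv} gives the stated bound. For $v=u_b$, apply the same argument to $B^{\mathsf T}$.
\end{proof}

\begin{lemma}\label{lem:moments}
Let $B\in\calo_s$ be connected, and let $n\ge s-1$. If $\psi$ $\eta$-fits $\Phi$, then
\[
I_B(\psi)=\sum_jI_B\Big(\sum_{y\in A_j}\varphi_j(y)\ket y\Big)+O_s(\eta^{1/672}).
\]
\end{lemma}
\begin{proof}
Let $E$ be a factor witnessing the fit, and put $f=E\Phi$ and $f_j=E_j\varphi_j$. The vectors $\psi$, $f$, $f_j$ and $\psi-f$ all have norm at most $4$. Replace $\psi$ by $f$ in one argument of $\Lambda_B$ at a time. Lemma~\ref{lem:vn}(a) gives $I_B(\psi)=I_B(f)+O_s(\eta^{1/672})$.

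Order the $2s$ arguments so that each one after the first is adjacent to an earlier one in the bipartite graph of $B$. Let $Z_l$ be the sum over $j$ of the value of $\Lambda_B$ with $f_j$ in the first $l$ arguments and $f$ in the others. Then $Z_1=I_B(f)$ and $Z_{2s}=\sum_jI_B(f_j)$. The difference $Z_l-Z_{l+1}$ is a sum, over $i\ne j$, of terms that have $f_i$ and $f_j$ in two adjacent arguments. Expand these two arguments into the stabilizer states of their cells. Lemma~\ref{lem:vn}(b) gives
\[
|Z_l-Z_{l+1}|\le4^{2s}\sum_{i\ne j}\|\varphi_i\|_1\|\varphi_j\|_1(\eta/D)^5\le4^{2s}\cdot4D\,(\eta/D)^5=O_s(\eta).
\]
Finally, $R(B)$ commutes with $U_j^{\otimes s}$, so $I_B(f_j)=I_B(U_j^\dagger f_j)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Let $B\in\calo_t$. Permuting the rows or the columns of $B$ does not change $I_B$. So we may assume that $B$ is block diagonal, with one block for each component of its bipartite graph. The blocks are square because $B$ is invertible, and they preserve weight modulo $4$. On a state, $I_B$ is the product of the invariants of the blocks, each of which has modulus at most $1$. A $1\times1$ block contributes $1$, and Lemma~\ref{lem:moments} applies to every other block. Hence $|I_B(\psi)-I_B(\chi)|=O_t(\eta^{1/672})$. Now apply Lemma~\ref{lem:twirl}.
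\end{proof}

\subsection{Transport Arguments}\label{subsec:transport}

Two states that fit the same template need not be close to being Clifford-equivalent, since their cells may be in different relative positions. We can still compare them by using a different Clifford unitary near each cell.

\begin{lemma}[Transport]\label{lem:transport}
Suppose that $\psi$ and $\psi'$ both $\eta$-fit a template $\Phi$ of size $D$. Let $T_1,\dots,T_m$ be stabilizer states, assume that $2^n>2mD(D/\eta)^4$, and put $\kappa=\eta^{1/(2m+2)}$. Then one can split the $T_i$ into groups, and apply one Clifford unitary to each group, so that the resulting states $T_i'$ satisfy the following.
\begin{enumerate}
\item[(a)] If $T_i$ and $T_l$ are in different groups, then $d(T_i,T_l)$ and $d(T_i',T_l')$ are at least $2\log(1/\kappa)$. In particular, $|\ip{T_i}{T_l}-\ip{T_i'}{T_l'}|\le2\kappa$ for all $i,l$.
\item[(b)] $|\ip{T_i}\psi-\ip{T_i'}{\psi'}|\le6\eta$ for all $i$.
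\item[(c)] For all $c\in\C^m$, we have $\st{\psi'-\sum_ic_iT_i'}\le\st{\psi-\sum_ic_iT_i}+6\eta+2\kappa\|c\|_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $E$ and $E'$ be factors witnessing the two fits, with unitaries $U_j,U_j'$ and Lagrangians $L_j,L_j'$. Put $b=\log(D/\eta)$ and $\omega=b/(m+1)$. Both factors have rank at least $10b$, and $\omega\ge2\log(1/\kappa)$.

Split $[2b,4b)$ into $m+1$ intervals of length $2\omega$. One of them, say $[\mu-\omega,\mu+\omega)$, contains none of the $m$ numbers $\min_jd(T_i,L_j)$. Say that a stabilizer state $S$ is in \emph{zone} $j\ge1$ if $d(S,L_j)<\mu$, and in zone $0$ if there is no such $j$. The zones are disjoint, because $2\mu<10b$. Define primed zones in the same way from the $L_j'$. Group the $T_i$ according to their zones.

For $j\ge1$, apply $G_j=U_j'U_j^\dagger$ to group $j$. To group $0$, apply a Clifford unitary $G_0$ that moves each of its members to distance at least $4b$ from every $L_j'$. Such a $G_0$ exists by Lemma~\ref{lem:random}(a), a union bound over at most $mD$ pairs, and the assumption on $n$.

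For $j\ge1$, the members of group $j$ are within $\mu-\omega$ of $L_j$. The members of group $0$ are at distance at least $\mu+\omega$ from every $L_j$. The same statements hold with primes. By the triangle inequality,
\begin{equation}\label{eq:zones}
d(S,T_i)\ge\omega\quad\text{whenever $S$ is in zone $j$ and $T_i$ is not in group $j$,}
\end{equation}
and likewise with primes. This proves (a).

Put $f_j=E_j\varphi_j$ for $j\ge1$, and $f_0=0$. A state $S$ in zone $j$ is at distance at least $2b$ from every $L_l$ with $l\ne j$. Since $\|\Phi\|_1\le2\sqrt D$, it follows that
\begin{equation}\label{eq:local}
|\ip S{\psi-f_j}|\le\eta+2^{-b}\|\Phi\|_1\le3\eta.
\end{equation}
The same bound holds in the primed zone $j$, with $\psi'$ and $G_jf_j$ in place of $\psi$ and $f_j$. Taking $S=T_i$ and $S=T_i'$ proves (b).

For (c), put $h_j=f_j-\sum_{i\text{ in group }j}c_iT_i$. Let $S'$ be a stabilizer state in the primed zone $j$, and let $S=G_j^\dagger S'$. By the primed versions of \eqref{eq:zones} and \eqref{eq:local},
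\[
\Big|\Big\langle S',\psi'-\sum_ic_iT_i'\Big\rangle\Big|\le|\ip S{h_j}|+3\eta+\kappa\|c\|_1.
\]
If $S$ is in zone $j$, the unprimed versions give $|\ip S{h_j}|\le\st{\psi-\sum_ic_iT_i}+3\eta+\kappa\|c\|_1$. This is always the case when $j\ge1$. If $j=0$ and $S$ is in another zone, then \eqref{eq:zones} gives $|\ip S{h_0}|\le\kappa\|c\|_1$. In both cases (c) follows.
\end{proof}

We now transport an arbitrary state. Here again there are two levels: a coarse factor describes the state, and the accuracy of the common template is chosen as a function of the size of that factor.

\begin{lemma}\label{lem:transfer}
For every $\eta\in(0,1/2]$ there is an $\eta'>0$ such that the following holds for every $D$ and all $n\ge n_0(\eta,D)$. Suppose that $\psi$ and $\psi'$ both $\eta'$-fit a template of size at most $D$. Then for every state $\chi$ there is a state $\chi'$ such that $\chi$ and $\chi'$ both $\eta$-fit some template, and $|\ip\psi\chi-\ip{\psi'}{\chi'}|\le\eta$.
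\end{lemma}
\begin{proof}
Let $\zeta>0$ be small in terms of $\eta$. The implied constants below are absolute. Apply Theorem~\ref{thm:decomp} to $\psi$ and $\chi$ with $\tau=\zeta^2$. We get a $\zeta^2$-separated factor $F$ whose size is bounded in terms of $\zeta$. Put
\[
\Psi=F^\dagger\psi,\qquad\Xi=F^\dagger\chi,\qquad g=\psi-F\Psi,\qquad h=\chi-F\Xi.
\]
Then $\st g,\st h\le3\zeta^2$. By Lemma~\ref{lem:iso}, $\Xi$ is a template, and
\begin{equation}\label{eq:split}
\|\Xi\|^2+\|h\|^2=1+O(\zeta^2),\qquad\ip\psi\chi=\ip\Psi\Xi+\ip gh+O(\zeta^2).
\end{equation}

Apply Lemma~\ref{lem:transport} to the list of all states in the cells of $F$. States in the same cell are at distance $0$, so they fall into the same group. The transported states therefore form a factor $F'$ of the same shape. If $\eta'$ is small enough in terms of $\zeta$, then parts (a), (b) and (c) give, respectively:
\begin{itemize}
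\item $F'$ is $\zeta^2$-separated;
\item $\|F'^\dagger\psi'-\Psi\|\le\zeta^2$;
\item $g'=\psi'-F'\Psi$ has $\st{g'}\le4\zeta^2$.
\end{itemize}
It follows that $\|F'^\dagger g'\|=O(\zeta^2)$. Also, $\|g'\|^2$ and $\|g\|^2$ both equal $1-\|\Psi\|^2+O(\zeta^2)$, so $\|g'\|=\|g\|+O(\zeta)$.

By Lemma~\ref{lem:random}(b), there is a unit vector $u$ with $\st u\le\zeta$ that is orthogonal to $\psi'$ and to the image of $F'$. If $\|g\|<\sqrt\zeta$, put $h'=\|h\|u$. Otherwise $\|g'\|\ge\sqrt\zeta/2$, and we put
\[
h'=\alpha\frac{g'}{\|g'\|}+\sqrt{\|h\|^2-|\alpha|^2}\;u,\qquad\text{where }\alpha=\frac{\ip gh}{\|g\|}.
\]
In both cases,
\[
\|h'\|=\|h\|,\qquad\st{h'}=O(\zeta),\qquad\|F'^\dagger h'\|=O(\zeta),\qquad\ip{g'}{h'}=\ip gh+O(\sqrt\zeta).
\]
Let $v=F'\Xi+h'$. Comparing with \eqref{eq:split}, we get $\|v\|=1+O(\zeta)$ and $\ip{\psi'}v=\ip\psi\chi+O(\sqrt\zeta)$. The state $\chi'=v/\|v\|$ satisfies $\st{\chi'-F'\Xi}=O(\zeta)$. For small enough $\zeta$, both $\chi$ and $\chi'$ $\eta$-fit $\Xi$, and the two inner products differ by at most $\eta$.
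\end{proof}

To apply Lemma~\ref{lem:transport} to a state of low rank, we need to bound its coefficients. The next lemma, and the idea of proving it by compactness, are due to Mehraban and Tahmasbi \cite{MT}. We include a short proof.

\begin{lemma}\label{lem:gram}
For every $k$ there is a $\xi_k\ge1$ such that every state of stabilizer rank at most $k$, on any number of qubits, can be written as $\sum_{i\le m}c_iT_i$ with $m\le k$, stabilizer states $T_i$, and $\|c\|_1\le\xi_k$.
\end{lemma}
\begin{proof}
It suffices to bound from below the least eigenvalue of the Gram matrix of $m$ linearly independent stabilizer states, for each fixed $m$. Choose phases as in Fact~\ref{fact:stab}(c). A nonzero inner product is then a positive multiple of a Gaussian integer whose norm is a power of $2$. It therefore equals $2^{-d/2}$ times an eighth root of unity, where $d$ is the distance between the two states.

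Suppose that the least eigenvalue tends to $0$ along a sequence of $m$-tuples. Pass to a subsequence in which, for each pair of indices, either the distance tends to infinity, or both the distance and the inner product are constant. By the triangle inequality, the second alternative is an equivalence relation. The Gram matrices thus converge to a block diagonal matrix. Each block is a principal submatrix of a positive definite matrix, so the limit is positive definite. This is a contradiction.
\end{proof}

\subsection{The Proof of Testability}

All our estimators come from the following observation.

\begin{observation}\label{obs:est}
Let $D$ be the size bound in Theorem~\ref{thm:learn} for a given $\eta$. Suppose that for $n\ge n_0$, any two states that $\eta$-fit a common template of size at most $D$ have distances from $\calp$ that differ by at most $\eps$. Then a two-copy algorithm estimates $\dist(\psi,\calp)$ to within $\eps$, using $2^{2^{O(1/\eta^2)}}+\poly(2^{n_0}/\eps)$ copies.
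\end{observation}
\begin{proof}
For $n<n_0$, use tomography by Pauli measurements. Otherwise learn a template $\Phi$, choose any $n$-qubit state $\psi'$ that $\eta$-fits $\Phi$, and output $\dist(\psi',\calp)$. If there is no such state, output $0$. The answer is correct whenever $\psi$ itself $\eta$-fits $\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Let $f_k(\psi)$ be the maximum of $|\ip\chi\psi|$ over states $\chi$ of rank at most $k$. The squared distance of $\psi$ from the property is $2-2f_k(\psi)$. We may assume that $\eps\le1$. Put
\[
\xi=\xi_k,\qquad\kappa=\frac{\eps^2}{14\xi^2},\qquad\eta=\kappa^{2k+2}.
\]
Suppose that $\psi$ and $\psi'$ both $\eta$-fit a template of size at most $D$, and that $2^n>2kD(D/\eta)^4$.

Let $\chi=\sum_ic_iT_i$ attain $f_k(\psi)$, written as in Lemma~\ref{lem:gram}. Transport the $T_i$ by Lemma~\ref{lem:transport}, and let $v=\sum_ic_iT_i'$. This vector has stabilizer rank at most $k$. Part (a) of that lemma gives $\|v\|^2\le1+2\kappa\xi^2$, and part (b) gives $|\ip v{\psi'}|\ge f_k(\psi)-6\eta\xi$. Hence
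\[
f_k(\psi)\le\|v\|f_k(\psi')+6\eta\xi\le f_k(\psi')+7\kappa\xi^2=f_k(\psi')+\eps^2/2.
\]
By symmetry, the two squared distances differ by at most $\eps^2$, so the distances differ by at most $\eps$. For fixed $k$ we have $1/\eta=\poly(1/\eps)$, and Observation~\ref{obs:est} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Clearly (3) implies (1).

Assume (1), and take a tester for distance $\eps$ that uses $t$ copies. Suppose that $\chi\in\calp$ and $\dist(\psi,\calp)>\eps$. The same is then true of $U\chi$ and $U\psi$ for every Clifford unitary $U$. So the tester accepts $\calt_t(\chi)$ with probability at least $2/3$ and $\calt_t(\psi)$ with probability at most $1/3$. Thus $\|\calt_t(\chi)-\calt_t(\psi)\|_1\ge1/3$. Take $\eta$ and $n_0$ from Theorem~\ref{thm:count} for $t$ and $1/4$. For $n\ge n_0$, the two states cannot $\eta$-fit a common template. This proves (2).

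Assume (2). Take $\eta$ from the definition of regularity for $\eps/2$; we may assume that $\eta\le\eps^2/8$. Take $\eta'$ from Lemma~\ref{lem:transfer}, and let $D$ be the size bound in Theorem~\ref{thm:learn} for $\eta'$. Let $n$ be large, and suppose that $\psi$ and $\psi'$ both $\eta'$-fit a template of size at most $D$. Given $\chi\in\calp$, let $\chi'$ be as in Lemma~\ref{lem:transfer}. Regularity gives $\dist(\chi',\calp)\le\eps/2$, and the bound on inner products gives $\|\psi'-\chi'\|^2\le\|\psi-\chi\|^2+2\eta$. Therefore
\[
\dist(\psi',\calp)\le\|\psi-\chi\|+\sqrt{2\eta}+\eps/2\le\|\psi-\chi\|+\eps.
\]
Taking the infimum over $\chi$ and using symmetry, we get $|\dist(\psi,\calp)-\dist(\psi',\calp)|\le\eps$. Observation~\ref{obs:est} now gives (3).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:apps}]
(a) If $k(n)$ is bounded, apply Theorem~\ref{thm:rank}. Otherwise, consider a sequence of $n$ along which $k(n)\to\infty$. Take a random state on $\lfloor\log k(n)\rfloor$ qubits and pad it with zeros. The result has rank at most $k(n)$. By Lemma~\ref{lem:random}(b) and Fact~\ref{fact:stab}(d), its stabilizer norm is $o(1)$ with high probability.

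A random state on $n$ qubits also has stabilizer norm $o(1)$. Its projection onto a fixed subspace of dimension at most $k(n)$ has squared norm at least $1/2$ with probability $e^{-\Omega(2^n)}$. Only $2^{O(n^2k(n))}=2^{o(2^n)}$ subspaces are spanned by at most $k(n)$ stabilizer states. So with high probability this state is at distance more than $1/2$ from the property. For each $\eta$ and all large $n$ in the sequence, both states $\eta$-fit the empty template. The property is thus not regular, and by Theorem~\ref{thm:main} it is not testable.

(b) Suppose that each $\chi_n$ is within $\eps/2$ of a state $\tilde\chi_n$ of nullity at most $k$. It suffices to estimate the distance from the orbit of $\tilde\chi_n$ to within $\eps/2$. A member $\chi$ of this orbit is a combination of at most $2^k$ orthonormal stabilizer states with a common Lagrangian. If $\psi$ and $\psi'$ $\eta$-fit a common template of bounded size and $n$ is large, then Lemma~\ref{lem:transport} moves all these stabilizer states by one Clifford unitary $G$, and
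\[
|\ip\chi\psi-\ip{G\chi}{\psi'}|\le6\eta\,2^{k/2}.
\]
So Observation~\ref{obs:est} applies for small enough $\eta$.

Conversely, suppose that the property is testable. Take $\eta$ and $n_0$ from its regularity for $\eps$. Apply Theorem~\ref{thm:decomp} to $\chi_n$, with $\tau$ a small constant multiple of $\eta$. We get $\chi_n=F\Xi+h$, where $\Xi=F^\dagger\chi_n$. Relabel so that the labels of $\Xi$ use only the first $D_*$ coordinates.

By Lemma~\ref{lem:random}, there is an $n_1=n_1(\tau)$ for which $\calh_{n_1}$ has a $\tau$-separated factor $F'$ of the same shape, and a unit vector $u$ with $\st u\le\tau$ that is orthogonal to the image of $F'$. By Lemma~\ref{lem:iso}, the vector $F'\Xi+\|h\|u$ has norm $1+O(\tau)$. Normalize it and pad it with zeros. Padding changes neither stabilizer norms nor distances between Lagrangians, so the result $\eta$-fits $\Xi$, as does $\chi_n$. For $n\ge\max(n_0,n_1)$, this state of nullity at most $n_1$ is therefore within $\eps$ of the orbit of $\chi_n$. Nullity is Clifford-invariant and never exceeds $n$, so $k=\max(n_0,n_1)$ works for all $n$.
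\end{proof}

\begin{thebibliography}{BBC{\etalchar{+}}19}
\providecommand{\etalchar}[1]{$^{#1}$}

\bibitem[Aar18]{Aar} S.~Aaronson. Shadow tomography of quantum states. In \emph{STOC}, 2018.

\bibitem[AFKS00]{AFKS} N.~Alon, E.~Fischer, M.~Krivelevich and M.~Szegedy. Efficient testing of large graphs. \emph{Combinatorica} 20, 2000.

\bibitem[AFNS09]{AFNS} N.~Alon, E.~Fischer, I.~Newman and A.~Shapira. A combinatorial characterization of the testable graph properties: it's all about regularity. \emph{SIAM J. Comput.} 39, 2009.

\bibitem[ABD24]{ABD} S.~Arunachalam, S.~Bravyi and A.~Dutt. A note on polynomial-time tolerant testing stabilizer states. arXiv:2410.22220.

\bibitem[AD24]{AD} S.~Arunachalam and A.~Dutt. Polynomial-time tolerant testing stabilizer states. arXiv:2408.06289.

\bibitem[AD25]{AD2} S.~Arunachalam and A.~Dutt. Learning stabilizer structure of quantum states. arXiv:2510.05890.

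\bibitem[BvDH24]{BvDH} Z.~Bao, P.~van Dordrecht and J.~Helsen. Tolerant testing of stabilizer states with a polynomial gap via a generalized uncertainty relation. arXiv:2410.21811.

\bibitem[BFL13]{BFL} A.~Bhattacharyya, E.~Fischer and S.~Lovett. Testing low complexity affine-invariant properties. In \emph{SODA}, 2013.

\bibitem[BL25]{BL} L.~Bittel and L.~Leone. Operational interpretation of the stabilizer entropy. Preprint, 2025.

\bibitem[BBC+19]{BBCCGH} S.~Bravyi, D.~Browne, P.~Calpin, E.~Campbell, D.~Gosset and M.~Howard. Simulation of quantum circuits by low-rank stabilizer decompositions. \emph{Quantum} 3, 2019.

\bibitem[BSS16]{BSS} S.~Bravyi, G.~Smith and J.~Smolin. Trading classical and quantum computational resources. \emph{Phys. Rev. X} 6, 2016.

\bibitem[BGJ23]{BGJ} K.~Bu, W.~Gu and A.~Jaffe. Stabilizer testing and magic entropy. Preprint, 2023.

\bibitem[CGYZ24]{CGYZ} S.~Chen, W.~Gong, Q.~Ye and Z.~Zhang. Stabilizer bootstrapping: a recipe for efficient agnostic tomography and magic estimation. arXiv:2408.06967.

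\bibitem[Dut26]{Dutt} A.~Dutt. A note on tomography of states with low stabilizer rank. arXiv:2610.03658.

\bibitem[FN07]{FN} E.~Fischer and I.~Newman. Testing versus estimation of graph properties. \emph{SIAM J. Comput.} 37, 2007.

\bibitem[GIKL23]{GIKL23} S.~Grewal, V.~Iyer, W.~Kretschmer and D.~Liang. Low-stabilizer-complexity quantum states are not pseudorandom. In \emph{ITCS}, 2023.

\bibitem[GIKL24]{GIKL24} S.~Grewal, V.~Iyer, W.~Kretschmer and D.~Liang. Improved stabilizer estimation via Bell difference sampling. In \emph{STOC}, 2024.

\bibitem[GNW21]{GNW} D.~Gross, S.~Nezami and M.~Walter. Schur--Weyl duality for the Clifford group with applications: property testing, a robust Hudson theorem, and de Finetti representations. \emph{Comm. Math. Phys.} 385, 2021.

\bibitem[HL13]{HL} H.~Hatami and S.~Lovett. Estimating the distance from testable affine-invariant properties. In \emph{FOCS}, 2013.

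\bibitem[MT24]{MT} S.~Mehraban and M.~Tahmasbi. Improved bounds for testing low stabilizer complexity states. arXiv:2410.24202.

\bibitem[MdW16]{MdW} A.~Montanaro and R.~de Wolf. A survey of quantum property testing. \emph{Theory of Computing Graduate Surveys} 7, 2016.

\bibitem[SL26]{SL} P.~Sinha and B.~Lovitz. Improved bounds on stabilizer extent and Clifford rank. arXiv:2610.06819.

\bibitem[Yos14]{Yos} Y.~Yoshida. A characterization of locally testable affine-invariant properties via decomposition theorems. In \emph{STOC}, 2014.

\end{thebibliography}

\end{document}
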